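# A limit law for the thickest intersection point of planar random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dembo, Peres, Rosen and Zeitouni found the leading order of the largest product of the local times of two independent planar random walks. For any number of walks, we find the second-order term and prove convergence in law to a randomly shifted Gumbel distribution. For one walk this proves the limit law conjectured by Jego.

## 1. Introduction

Let $S^1,\dots,S^m$ be independent discrete-time simple random walks on $\mathbb Z^2$, started at $0$. Let $L^i_t(x)$ be the number of visits of $S^i$ to $x$ up to step $t$, and put
$$T_t=\max_{x}\prod_{i=1}^m L^i_t(x).$$
Dembo, Peres, Rosen and Zeitouni proved that almost surely $T_t\sim(\log t)^2/\pi$ for $m=1$ [5], and $T_t\sim(\log t)^4/(4\pi^2)$ for $m=2$ [6, Theorem 1.1]. To my knowledge these remain the best results on $T_t$. The closest later results are the following.

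* Jego [10] found the scaling limit of the subcritical thick points of one walk and constructed intersections of subcritical Brownian chaos measures. In [9] he constructed the critical chaos and conjectured a limit law for the most visited site of one walk.
* Rosen [15] proved tightness for the thickest disc of one planar Brownian motion. He lists tightness for the lattice walk, and for intersections, as open problems.
* Biskup and Louidor [3] proved a limit law for one walk on a regular tree.
* Limit laws for planar cover times, which concern the minimal local time, appear in [7, 12, 17].

To state our result, let $W^1,\dots,W^m$ be independent planar Brownian motions from $0$, stopped at times $\tau^i$. Their circle local times are
$$\lambda^i_x(\epsilon)=\lim_{h\to0}\frac1{2h\epsilon}\int_0^{\tau^i}\mathbf 1\{\,\big||W^i_s-x|-\epsilon\big|<h\,\}\,ds .$$
Let $\mathbf e=(1,\dots,1)/\sqrt m$. For $K\in\mathbb N$ and $\xi\in[0,\infty)^m$ put
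$$\Psi_K(\xi)=K^{m/2}e^{-2K}\max\{2K-\langle\xi,\mathbf e\rangle,1\}\,\big(e^{2\langle\xi,\mathbf e\rangle}-1\big),\qquad 
Z_K=\int_{\mathbb R^2}\Psi_K\Big(\big(\lambda^i_x(e^{-K})^{1/2}\big)_{i\le m}\Big)dx .$$
The function $\Psi_K$ is continuous and increasing in each coordinate.

**Theorem.** For every $m\ge1$ there are constants $c_m,c_m'\in(0,\infty)$ such that the following hold for all $z\in\mathbb R$.

**(a)** If $\tau^i=1$, then $Z_K$ converges in law to a variable $Z\in(0,\infty)$, and
$$\lim_{t\to\infty}\mathbb P\Big(\sqrt{m\pi}\;T_t^{1/(2m)}\le\log t-\frac{m+3}4\log\log t+z\Big)=\mathbb E\exp(-c_mZe^{-2z}).$$

**(b)** If $\tau^i$ is the exit time from $[-1,1]^2$, then $Z_K$ converges in law to a variable $Z'\in(0,\infty)$. If $T'_N$ is the maximal product for the walks stopped on leaving $[-N,N]^2$, then
$$\lim_{N\to\infty}\mathbb P\Big(\sqrt{m\pi}\;(T'_N)^{1/(2m)}\le2\log N-\frac{m+3}4\log\log N+z\Big)=\mathbb E\exp(-c'_mZ'e^{-2z}).$$
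For $m=1$, $Z'$ has the law of the total mass of the critical Brownian multiplicative chaos of [9].

In the setting of [6], where $m=2$, it follows that
$$\frac{4\pi^2T_t-(\log t)^4}{(\log t)^3}+5\log\log t$$
converges to a nondegenerate law. For $m=1$, part (b) is the assertion about the maximum in [9, Conjecture 1]. We do not treat the point-process assertion of that conjecture or the continuum intersection local time of [6].

**Method.** We extend the walks to the cable graph [13] and measure local time on level sets of the potential kernel. After an excursion decoupling in the spirit of [5], this gives zero-dimensional Bessel processes, as for circle local times in [9]. A barrier in the style of Bramson [4] costs a factor $(\log N)^{-3/2}$, and each Bessel process costs a further $(\log N)^{-1/2}$. These factors produce the coefficient $(m+3)/4$. A Gaussian coupling handles the finest scales, and a conditional Chen–Stein argument (compare [2]) gives the limit.

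Constants $C,c$ may depend on $m$, $z$ and the stopping rule. Other dependence is indicated. All statements are for $N$ large given the other parameters.

## 2. Local times and decoupling

### Stopping rules

We first work with the following rules. Fix $\mathsf a,\mathsf h>0$ and $\mathsf q\in\mathbb N\cup\{\infty\}$, and let $N$ be a large real number. Consider the vertical lines with abscissa in $\lceil\mathsf hN\rceil\mathbb Z$. Stop each walk when it leaves $[-\mathsf aN,\mathsf aN]^2$ or completes its $\mathsf q$-th passage from one line to a different one, whichever happens first.

Let $\Gamma_N$ be the union of the lines and the outer boundary of the square. Then $0\in\Gamma_N$, and stopping depends only on the sequence of visits to $\Gamma_N$. The $W^i$ are stopped by the rescaled rule, whose grid we call $\Gamma$.

Put $\square=[-\mathsf a-1,\mathsf a+1]^2$. For $\mathcal A\subset\square$ let $\mathcal A_N=N\mathcal A\cap\mathbb Z^2$. With $L^i$ the visit counts of the stopped walks, set
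$$H(x)=\sqrt{m\pi}\,\Big(\prod_iL^i(x)\Big)^{1/(2m)},\qquad H^*(\mathcal A)=\max_{x\in\mathcal A_N}H(x).$$

### Level local times

Replace the edges of $\mathbb Z^2$ by unit intervals. Realise $S^i$ as the walk embedded in a Brownian motion $B^i$ on this cable graph [13].

Let $\rho$ be $\pi/2$ times the potential kernel, extended linearly on edges. It is harmonic off $0$ and vanishes at $0$. It equals $\pi/2$ at the neighbours of $0$ and is at least $\pi/2$ at all other vertices. Moreover $\rho(p)=\log|p|+\kappa+O(|p|^{-2})$ for a constant $\kappa$ [11, §4.4]. Put
$$n=\log N+\kappa,\qquad b_n=2n-\tfrac{m+3}4\log n .$$

*Level $r$ around $x$* is the set $\{\rho(\cdot-x)=r\}$. Let $D_x(r)=\{\rho(\cdot-x)\le r\}$ and $\phi_{x,r}=\rho(\cdot-x)\vee r$. The asymptotics of $\rho$ give
$$\|\phi_{x,r}-\phi_{y,r}\|_\infty\le C|x-y|e^{-r}.\tag{1}$$

The Laplacian of $\phi_{x,r}$ (the sum of outgoing slopes) is $2\pi\mu_{x,r}$, where $\mu_{x,r}$ is a probability measure on level $r$ and $\mu_{x,0}=\delta_x$. For a path with occupation density $\ell$, put $\Lambda_x(r)=2\pi\int\ell\,d\mu_{x,r}$. By the Itô–Tanaka formula, $\phi_{x,r}(B)-\frac12\Lambda_x(r)$ is a local martingale in the time variable. Hence $\rho(B-x)$ is a time-changed reflected Brownian motion, and $\Lambda_x(r)$ is its local time at $r$. Define
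$$X_x(r)=\big(\Lambda^i_x(r)^{1/2}\big)_{i\le m},\qquad Y_x(r)=\langle X_x(r),\mathbf e\rangle .$$

This representation has two consequences. First, given the embedded walk, successive visits to $x$ contribute independent exponential variables of mean $\pi$ to $\Lambda_x(0)$. Second, for $x\in\square_N$ and $r\le n$,
$$\Lambda^i_x(r)\text{ is stochastically dominated by an exponential of mean }2(n-r+C).\tag{2}$$

In particular $\mathbb P(X_x(n-K)\in\xi+[0,1]^m)\le e^{-|\xi|^2/(2K+2C)}$. Summing over unit cubes gives, at level $n-K$ with $1\le K\le n$,
$$\mathbb Ee^{2Y_x-2K}\le CK^C,\qquad \mathbb E\big[e^{2Y_x-2K};|X_x-2K\mathbf e|>K^{2/3}\big]\le Ce^{-cK^{1/3}},\qquad \mathbb Ee^{4Y_x}\le e^{CK}.\tag{3}$$

### Decoupling

Fix $x,r,\Delta$. A *piece* of a path starts on hitting level $r+\Delta/2$ and ends at the next hit of level $r+\Delta$. If a piece reaches level $r$, its *core* is the part between its first and last visits to $D_x(r)$.

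Let $\mathcal F_x(r,\Delta)$ be generated by the path segments outside the pieces, including their endpoints, and by the information of which pieces have a core. Let $k^i$ be the number of cores of the $i$-th walk, and $|k|=\sum_ik^i$.

An *ideal core* is the core of a path started from $\mu_{x,r}$ and stopped at level $r+\Delta$. Let $\mathbf P_k$ be the law under which walk $i$ consists of $k^i$ independent such paths. Under $\mathbf P_k$, $\Lambda^i_x(r)$ is a sum of $k^i$ independent exponentials of mean $2\Delta$.

By the Ray–Knight theorem [14, Ch. XI], under $\mathbf P_k$ and given $X_x(r)=\xi$, the coordinates of $(X_x(r-t))_{0\le t\le r}$ are independent zero-dimensional Bessel processes. Call their law $\mathsf P_\xi$.

**Lemma 1.** Consider finitely many independent paths that start outside $D_x(r+\Delta)$ and whose stopping depends only on their visits to a set disjoint from $D_x(r+\Delta)$. Let $\Delta$ exceed an absolute constant, and put $\varepsilon=e^{-\Delta/3}$. Given $\mathcal F_x(r,\Delta)$, the law of the cores has density between $e^{-\varepsilon|k|}$ and $e^{\varepsilon|k|}$ with respect to their law under $\mathbf P_k$.

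*Proof.* The pieces are conditionally independent, so consider one piece, started at $y$. Let $\sigma$ be the hitting time of levels $r$ and $r+\Delta$. Let $f\ge0$ be harmonic below level $r+\Delta/2$. The Harnack and difference estimates [11, §6.3] give $f=f(x)(1+O(e^{-\Delta/2}))$ on $D_x(r+1)$.

From a point $p$ at level $r+1$, level $r+\Delta$ is hit first with probability $1/\Delta$. Therefore
$$f(p)-\mathbb E_p[f(B_\sigma);B_\sigma\in D_x(r)]=\Delta^{-1}f(x)\big(1+O(\Delta e^{-\Delta/2})\big).\tag{4}$$

First take for $f$ the Green function of the disc below level $r+\Delta$, with pole $y$. The left side of (4) is then the Green function of the annulus. By the maximum principle, between levels $r$ and $r+1$ it is a constant multiple of $\rho(\cdot-x)-r$, up to a factor $1+O(\Delta e^{-\Delta/2})$. Its slopes at level $r$ are proportional to the entrance probabilities from $y$. So the entrance law is $\mu_{x,r}$ up to such a factor.

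Next take for $f$ the probability of exiting at a given point. Then (4) shows that the probability of exiting there without returning to level $r$ is independent of $p$, up to such a factor. Decompose at the last upcrossing from level $r$ to level $r+1$ and apply Bayes' formula. Conditioning on the exit point changes the law of the core by a factor $1+O(\Delta e^{-\Delta/2})$. ∎

We have $\mathbf P_k(|X_x(r)|\le M)\le e^{\varepsilon M^2}(1+2\Delta\varepsilon)^{-|k|}\le e^{\varepsilon M^2-\varepsilon|k|}$. So if $F\ge0$ is a functional of $(X_x(r'))_{r'\le r}$ that vanishes when $|X_x(r)|>M$, then
$$\mathbb E[F\mid\mathcal F_x(r,\Delta)]\le e^{\varepsilon M^2}\sup_\xi\mathsf P_\xi[F].\tag{5}$$

Let $K_x=K_*+\lceil2\log_+(N/\operatorname{dist}(x,\Gamma_N))\rceil$, with $K_*$ a large integer. Let $\mathcal V=\{x\in\square_N:K_x\le\log^2n\}$. Then
$$\#\{x\in\square_N:K_x>l\}\le CN^2e^{-l/2}\qquad(l\le\log^2n).\tag{6}$$

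For $K_x\le K\le\log^2n$, Lemma 1 applies with $(r,\Delta)=(n-K,\log^2K)$. Write $\mathcal F_x$ and $k_x$ for the corresponding σ-field and counts. After each core, the walk leaves the square without producing another core with probability at least $c/K$. Hence
$$\mathbb P(|k_x|>K^3)\le Ce^{-cK^2}.\tag{7}$$

## 3. Gaussian approximation at the finest scales

Put $r_0=\lceil\log^{50}n\rceil$ and $\Delta_0=\log^2n$, and fix $x$. An *observable* $\mathcal L$ is one of the following:

* a local time $\Lambda_y(j)$ with $D_y(j)\subset D_x(r_0)$, whose support is that of $\mu_{y,j}$;
* a visit count $\pi L(y)$ with $\rho(y-x)\le r_0/2$, whose support is the four edges at $y$.

Write $X(\mathcal L)=(\sqrt{\mathcal L^i})_{i\le m}$.

Consider one ideal core with parameters $(r_0,\Delta_0)$. Let $g$ be $\pi$ times the Green function of the disc below level $r_0+\Delta_0$. Then $g\mu_{x,j}=r_0+\Delta_0-\phi_{x,j}$. So every observable has mean $2\Delta_0$, and it has an exponential tail on scale $Cr_0$. Kac's moment formula gives
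$$\mathbb E[\Lambda_y(j)\Lambda_{y'}(j')]=8\Delta_0\iint g\,d\mu_{y,j}\,d\mu_{y',j'}.$$

Visit counts need a local correction (compare [1]). The difference $\pi L(y)-\Lambda_y(0)$ is a sum, over visits to $y$, of centred variables of variance $\pi^2$. By symmetry of the four edges, each summand is independent of the path before and after its visit. Thus the covariance of this difference with a level local time is $\mathbb EL(y)=2\Delta_0/\pi$ times a single-visit covariance. The latter does not depend on $n$, and it vanishes unless the level measure charges $y$ or the interior of an edge at $y$. The differences at distinct sites are uncorrelated.

In particular $\mathcal L-\Lambda_x(r_0)$ is uncorrelated with $\Lambda_x(r_0)$. Let $\zeta$ be the centred Gaussian field with covariance
$$(8\Delta_0)^{-1}\operatorname{Cov}\big(\mathcal L-\Lambda_x(r_0),\ \mathcal L'-\Lambda_x(r_0)\big).$$

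If $f=\phi_{y,j}-\phi_{y',j'}$, then $g(\mu_{y,j}-\mu_{y',j'})$ equals $-f$ plus the harmonic extension of the boundary values of $f$. Also $f\to0$ at infinity. Together with (1), these formulas give the following properties.

* **(Z1)** $t\mapsto\zeta(\Lambda_x(r_0-t))$ is a standard Brownian motion. Differences of $\zeta$ between observables supported in $D_x(j)$ are independent of $(\zeta(\Lambda_x(r)))_{r\ge j}$.
* **(Z2)** $\zeta(\Lambda_y(0))-\zeta(\Lambda_y(j))$ has variance $j$. It is independent of those $\zeta(\Lambda_x(r))$ whose supports miss $D_y(j)$.
* **(Z3)** $\zeta(\Lambda_y(j))-\zeta(\Lambda_{y'}(j))$ has variance at most $C|y-y'|e^{-j}$.
* **(Z4)** For finitely many observables with $y-x$ and $j$ fixed, the joint law of the differences converges as $n\to\infty$. For $y\ne x$, the variance of $\zeta(\pi L(y))-\zeta(\pi L(x))$ tends to $2\rho(y-x)-\pi/2>0$.

Take independent copies $\zeta^1,\dots,\zeta^m$, independent of the paths, and set
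$$\tilde X(\mathcal L)=X_x(r_0)+(\zeta^i(\mathcal L))_{i\le m}.$$
The *hybrid process* is $X_x(r)$ for $r\ge r_0$ and $\tilde X(\Lambda_x(r))$ for $r<r_0$. Call a probability *negligible* if it is at most $e^{-2n-n^{1/6}}$. A sum of $e^{O(r_0)}$ negligible terms is $o(e^{-2n})$.

**Lemma 2.** Work under $\mathbb P$ with $x\in\mathcal V$, or under $\mathbf P_k$ with parameters $(n-K,\log^2K)$ and $K,k$ fixed. There is an event $\mathcal E\in\mathcal F_x(r_0,\Delta_0)$ with the following properties.

(i) For each observable, $\mathcal E^c\cap\{\langle X(\mathcal L),\mathbf e\rangle\ge2n-n^{1/5}\}$ has negligible probability, and likewise for $\tilde X$. So does $\mathcal E\cap\{|X_x(r_0)-2n\mathbf e|>2n^{3/4}\}$.

(ii) Let $E\subset\mathcal E$ belong to $\mathcal F_x(r_0,\Delta_0)$. Let $X,\tilde X$ list the values of at most $2r_0$ observables. For every Borel set $\mathcal B$, with $\mathcal B^+$ its $n^{-1/10}$-neighbourhood,
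$$\mathbb P(E,X\in\mathcal B)\le(1+o(1))\,\mathbb P(E,\tilde X\in\mathcal B^+)+\text{negligible}.$$
The same holds with $X$ and $\tilde X$ exchanged.

*Proof.* Let $k'$ be the core counts for $(r_0,\Delta_0)$. Put $\xi^i=(2\Delta_0k'^i)^{1/2}$ and
$$\mathcal E=\{\langle\xi,\mathbf e\rangle\ge2n-n^{1/4},\ |\xi-2n\mathbf e|\le n^{3/4}\}.$$
After each core, the path escapes to level $n+C$ before producing another with probability at least $\Delta_0/n$. Hence
$$\mathbb P(|\xi|\ge t)\le n^{O(1)}e^{-t^2/(2n)}\qquad(t\le3n).$$
In particular $\mathbb P(\mathcal E)\le e^{-2n+3n^{1/4}}$.

When $|\xi|\le Cn$, the density in Lemma 1 is $1+o(1)$. Under $\mathbf P_{k'}$, Bernstein's inequality gives $\mathbf P_{k'}(|X(\mathcal L)-\xi|\ge t)\le Ce^{-ct^2/r_0^2}$ for all $t\ge0$, and the same holds for $\tilde X$.

(i) If only the second condition of $\mathcal E$ fails, then $|\xi|^2\ge4n^2+n^{3/2}-4n^{5/4}$, which has negligible probability. The case $\langle\xi,\mathbf e\rangle\in[2n-t-1,2n-t]$ with $t\ge n^{1/4}$ contributes at most $n^{O(1)}e^{-2n+2t-ct^2/r_0^2}$. The sum over $t$ is negligible. The last assertion follows directly from the Bernstein bound.

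(ii) We use Zaitsev's theorem [16] in the following weakened form. A sum of independent centred vectors in $\mathbb R^d$, each of norm at most $\beta$, can be coupled with a centred Gaussian vector of the same covariance so that they differ by more than $\delta$ with probability at most $Cd^3\exp(-\delta/(Cd^3\beta))$.

On $\mathcal E$ we have $\xi^i\asymp n$. Outside $\mathbf P_{k'}$-probability $e^{-n^{0.44}}$, all deviations $|X(\mathcal L)-\xi|$ are at most $n^{1/4}$, and then
$$\sqrt{\mathcal L^i}=\xi^i+\frac{\mathcal L^i-(\xi^i)^2}{2\xi^i}+O(n^{-1/2}).$$
The middle term is a sum of independent centred contributions of the cores.

Truncate the observables of each core at $n^{0.45}$ and recentre. The probability that a truncation occurs, and the changes in means and covariances, are at most $e^{-n^{0.44}}$. Apply Zaitsev's theorem with $d\le2mr_0$ and $\beta=C\sqrt d\,n^{-0.55}$. It couples $X-\xi$, with $\Lambda_x(r_0)$ added to the list, to a Gaussian vector within $n^{-1/9}$, outside probability $e^{-n^{0.41}}$.

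In each coordinate $i$, this Gaussian vector is a copy of $\zeta$ plus one independent normal variable common to all observables. Applying the coupling to $X_x(r_0)$ alone shows that $\tilde X-\xi$ is within $\sqrt d\,n^{-1/9}$ of a Gaussian vector with the same law, outside the same probability.

Thus (ii) holds under $\mathbf P_{k'}$ with additive error $2e^{-n^{0.41}}$. Apply Lemma 1 and integrate over $E$, using the bound on $\mathbb P(\mathcal E)$. ∎

## 4. One-dimensional estimates

Fix $z$ and set
$$v=\frac{b_n+z}n,\qquad U_x(r)=v(n-r)-Y_x(r),\qquad w(r)=\min(r,n-r),\qquad\gamma=\tfrac1{20},$$
$$\mathcal R=\{0,1,\dots,r_0\}\cup\{r\in[r_0+\Delta_0,n]:n-r\in\mathbb Z\}.$$
The only gap of $\mathcal R$ longer than $1$ has length at most $\Delta_0+1\le r_0^\gamma$. Uniformly for $0\le t\le n$,
$$e^{-v^2t/2}=(1+o(1))\,e^{-2t}\big(n^{(m+3)/2}e^{-2z}\big)^{t/n}.\tag{8}$$

The next lemma uses the optional-stopping approach to moving boundaries; compare [8].

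**Lemma 3.** Let $\beta$ be a standard Brownian motion and $A\ge1$. Let $\mathcal S\subset(0,\infty)$ be locally finite, and suppose $\mathcal S\cup\{0\}$ meets $[s-A-s^\gamma,s)$ for every $s>0$.

(a) If $\sigma=\min\{s\in\mathcal S:\beta(s)<-A-s^\gamma\}$, then
$$\sqrt t\,\mathbb P(\sigma>t)+\mathbb E[\beta(t)_+;\sigma>t]\le CA.$$

(b) Let $u\ge0$, $0\le f(s)\le A+s^\gamma$, and $\sigma=\min\{s\in\mathcal S:u+\beta(s)<f(s)\}$. Then $\|u+\beta(\sigma)\|_2\le C(A+u^{2\gamma})$, and
$$\mathbb E[u+\beta(t);\sigma>t]=u-\mathbb E[u+\beta(\sigma);\sigma\le t].$$

*Proof.* Let $\Theta=\sup\{|\beta(s)-\beta(s')|-s^\gamma: s'\ge0,\ 0\le s-s'\le A+s^\gamma\}$. A union bound over $\lfloor s\rfloor$ gives $\mathbb P(\Theta>t)\le Ce^{-ct}$ for $t\ge A$. So $\|\Theta\|_2\le CA$.

(a) Comparing with the preceding point of $\mathcal S\cup\{0\}$ gives $\beta(\sigma\wedge t)\ge-A-2(\sigma\wedge t)^\gamma-\Theta$. The Harris inequality and optional stopping then yield
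$$c\sqrt t\,\mathbb P(\sigma>t)\le\mathbb E[\beta(t)_+;\sigma>t]\le\mathbb E\,\beta(\sigma\wedge t)_-\le CA+2\,\mathbb E(\sigma\wedge t)^\gamma .$$
With $M=\sup_{s\le t}\sqrt s\,\mathbb P(\sigma>s)$ we have $\mathbb E(\sigma\wedge t)^\gamma\le CM^{2\gamma}$. Hence $M\le C(A+M^{2\gamma})$, so $M\le CA$, and (a) follows.

(b) Similarly, $|u+\beta(\sigma)|\le A+\sigma^\gamma+\Theta$. Part (a), with $A+u$ in place of $A$, gives $\mathbb E\sigma^{2\gamma}\le C(A+u)^{4\gamma}$. The identity is optional stopping. ∎

Under $\mathsf Q_\xi$, let $X$ start from $\xi$ at a level $a$ and evolve, as the level decreases, as a Brownian motion with drift $v\mathbf e$. Then $U$ is a standard Brownian motion started from $u=U(a)$.

Let $b\le a-1$, with $a,b\in\mathcal R$. Let $\mathcal S$ be $\mathcal R\cap[b,a]$ with at most $A$ points removed, and put $A'=A+w(a)^\gamma+w(b)^\gamma$. Then
$$\mathsf Q_\xi\big(U\ge-A-w^\gamma\text{ on }\mathcal S,\ U(b)\in[u',u'+1]\big)\le\frac{C(A'+|u|)(A'+|u'|)}{(a-b)^{3/2}}.\tag{9}$$
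To see this, apply Lemma 3(a) to the increments on the first third of the interval and to the reversed increments on the last third. The increment over the middle third is independent of both and has density at most $C(a-b)^{-1/2}$.

A zero-dimensional Bessel process has drift $-1/(2X)$. So Girsanov's theorem gives, on the event that no coordinate is absorbed by level $b$,
$$\frac{d\mathsf P_\xi}{d\mathsf Q_\xi}=e^{-v^2(a-b)/2+v(U(b)-U(a))}\prod_i\Big(\frac{\xi^i}{X^i(b)}\Big)^{1/2}\mathcal D,\qquad \mathcal D=\mathbf 1\{X>0\}\exp\Big(-\frac38\sum_i\int_b^a\frac{dr}{X^i(r)^2}\Big)\le1.\tag{10}$$

For the hybrid process, the same formula holds with the product and $\mathcal D$ evaluated at $r_0$ instead of $b$. In that case $\mathsf Q_\xi$ also carries the fields $\zeta^i$, tilted by $\exp(v\langle\zeta(\Lambda_x(0)),\mathbf e\rangle-v^2r_0/2)$. The tilt changes only their means.

**Lemma 4.** Let $K_x\le K\le\log^2n$. Let $F\ge0$ be a functional of $(X_x(r))_{b\le r\le n-K}$ that vanishes unless $|X_x(n-K)|\le MK$ and $\min_iX^i_x(b)\ge(n-b)/\sqrt m$. Then
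$$\mathbb EF\le C_MK^C\alpha,\qquad \alpha=(n-b)^{-m/2}e^{-v^2(n-b)/2}\sup_\xi\mathsf Q_\xi[e^{vU(b)}F].$$
For $b\le r_0$, the factor before the supremum is at most $Cn^{3/2}e^{-2(n-b)}$. For such $b$ the bound also holds for the hybrid process, with the condition on the minimum imposed at level $r_0$.

*Proof.* By (10), $\mathsf P_\xi[F]\le C_MK^{m/2}\alpha\, e^{2\langle\xi,\mathbf e\rangle-2K}$. On $\{|k_x|\le K^3\}$, two applications of Lemma 1 give
$$\mathbb E[F\mid\mathcal F_x]\le C_MK^{m/2}\alpha\,\mathbb E[e^{2Y_x(n-K)-2K}\mid\mathcal F_x].$$
Now use (3). By (5) and (7), the complementary event contributes at most $C_MK^{m/2}\alpha\, e^{2MK-cK^2}$. The bound on the prefactor follows from (8). ∎

## 5. Barriers and good points

Let $\Omega_A$ be the event that, for all $x\in\mathcal V$ and $r\in\mathcal R$,
$$|X_x(r)|\le2(n-r)+A\log(n-r+2),\tag{11}$$
$$U_x(r)\ge-A-w(r)^\gamma.\tag{12}$$

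**Lemma 5.** $\lim_{A\to\infty}\limsup_N\mathbb P(\Omega_A^c)=0$.

*Proof. Step 1: the bound (11).* Fix $r$ and put $s=n-r+2$. For one path, let $f=\phi_{x,r}-\phi_{y,r}$ and $\Xi=\Lambda_x(r)-\Lambda_y(r)$. If $|\lambda|\,\|f\|_\infty\le1/4$, then
$$(1-2\lambda f(B))\exp\Big(\lambda\int\frac{d\Xi}{1-2\lambda f(B)}\Big)$$
is a positive local martingale. Therefore
$$\mathbb E\exp\big(\lambda\Xi-4\lambda^2\|f\|_\infty(\Lambda_x(r)+\Lambda_y(r))\big)\le3.$$
By Cauchy–Schwarz, (1) and (2),
$$\mathbb E\exp(c2^{l/2}|\Xi|)\le C\qquad\text{if }|x-y|\le C2^{-l}e^r/s,\ l\ge0.\tag{13}$$

Partition $\square_N$ into at most $Cs^2e^{2s}$ dyadic squares of side comparable to $\max(1,e^r/s)$. Subdivide them dyadically down to single sites, and choose a representative in each subsquare. A *link of depth $l$* joins the representative of a subsquare of generation $l$ to that of its parent. Each initial square has at most $4^l$ such links.

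Fix an initial square and $t\ge1$. By (2) and (13), outside probability $Ct^me^{-t}$ the following both hold:

* $|X|^2\le2(s+C)t$ at its representative;
* $|X|^2$ changes by at most $C2^{-l/2}(t+2l)$ along every link of depth $l$.

Take $t=2s+A\log s$. Outside probability $Cs^{2-A}t^m$, we get $|X_x(r)|^2\le(2s+C)t$ for all $x\in\square_N$. For large $A$ this implies (11). The error probabilities, summed over $r\in\mathcal R$, tend to $0$ as $A\to\infty$.

*Step 2: the bound (12).* Assume (11) with constant $A_0$. Since $(2-v)(n-r)\le C\log(n-r+2)$, the bound (12) holds for all $r\ge r_0$ once $A$ is large in terms of $A_0$.

For the remaining levels we decompose at the first violation, as in [15]. For $j<r_0$, let $E_j$ be the event that (11) holds with $A_0$ and that $j$ is the largest level at which (12) fails for some site.

Partition the lattice into dyadic squares of side comparable to $\max(1,ce^j)$. In each square meeting $\mathcal V$ choose a representative $x\in\mathcal V$. By (1), for small $c$ we have $D_y(j)\subset D_x(j+1)$ for all $y$ in the square. On $E_j$, some square contains a site $y$ with
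$$Y_y(j)-Y_x(j+1)>\theta:=v+A+j^\gamma+U_x(j+1)\ge\tfrac12 .$$
Since $Y_y(j)\ge2n-n^{1/5}$, Lemma 2(i) lets us assume that the event $\mathcal E$ at $x$ occurs.

Chain from $x$ to $y$ at level $j$ as in Step 1, counting $Y_x(j)-Y_x(j+1)$ as a link of depth $0$. Some link of depth $l\le Cr_0$ has increment greater than $\theta/(2(l+1)^2)$.

For each link separately, apply Lemma 2(ii) to this event together with the barrier conditions at $x$ on levels $\ge j+1$. In the hybrid model, (Z1) and (Z3) show that the link is independent of the process at those levels and has variance at most $C2^{-l}$. Its conditional probability, summed over links, is at most
$$\sum_l4^l\exp\big(-c2^l\theta^2/(l+1)^4\big)\le Ce^{-c\theta^2}.$$

By Lemma 4 and (9), the contribution of one square is therefore at most $e^{O(r_0)}$ negligible terms plus
$$C_{A_0}K_x^Ce^{-2(n-j)}\sum_{\theta\in\mathbb N}(A+j^\gamma+\theta)^2e^{v(\theta-A-j^\gamma)-c\theta^2}.$$
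By (6), the sum of $K_x^C$ over the representatives is at most $Ce^{2(n-j)}$. Hence
$$\sum_j\mathbb P(E_j)\le C_{A_0}\sum_je^{-A-j^\gamma}+o(1).$$
Let $A\to\infty$ and then $A_0\to\infty$. ∎

A *region* is a finite union $\mathcal A$ of closed squares in $\square\setminus\Gamma$. On $\mathcal A_N$ the numbers $K_x$ are bounded.

Let $J<K$ be large integers, with $K\ge2K_x$ on $\mathcal A_N$. Define $G_x$ as the intersection of the following events.

* **(G1)** $|X_x(n-K)-2K\mathbf e|\le K^{2/3}$ and $2K-Y_x(n-K)\ge K^{1/4}$.
* **(G2)** $U_x(r)\ge w(r)^\gamma$ for all $r\in\mathcal R\cap[J,n-K]$.
* **(G3)** $U_x(0)\le J$ and $\min_iX_x^i(0)\ge n/\sqrt m$.

At any level $r$ where (G2) holds, $|X_x(r)|\le\sqrt m\,Y_x(r)\le2\sqrt m(n-r)$.

For $a\in\mathcal R\cap(J,n-K]$, let $G^a$ consist of (G3) and of (G2) at levels $\le a$. By (8), (9) and (10),
$$\sup_\xi\mathsf P_\xi(G^a)\le C_J\,w(a)^Ce^{-2a-\frac32w(a)^\gamma}.\tag{14}$$
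Indeed, for $a\ge n/2$ the factor $n^{(m+3)a/(2n)}$ in (8) is cancelled by $n^{-m/2}a^{-3/2}$. For $a<n/2$ use $n^{a/n}\le a$. In both cases $(1+u)e^{-vu}\le Ce^{-\frac32w(a)^\gamma}$ for $u\ge w(a)^\gamma$.

Finally, put
$$Z_K^N(\mathcal A)=N^{-2}\sum_{x\in\mathcal A_N}\Psi_K(X_x(n-K)),\qquad \psi_x=\Psi_K(X_x(n-K))\,\mathbf 1\{\text{(G1)},\ |k_x|\le K^3\}.$$

**Lemma 6.**

(a) $\limsup_N\mathbb P(H^*(\square)>b_n+t)$ and $\limsup_K\limsup_N\mathbb P(Z_K^N(\square)>t)$ tend to $0$ as $t\to\infty$.

(b) For each $\epsilon>0$, both $\limsup_N\mathbb P(H^*(\square\setminus\mathcal A)>b_n+z)$ and $\limsup_K\limsup_N\mathbb P(Z_K^N(\square\setminus\mathcal A)>\epsilon)$ tend to $0$ as the area of $\square\setminus\mathcal A$ tends to $0$.

(c) Fix a region $\mathcal A$, and let $x^*$ be the lexicographically first maximiser of $H$ on $\mathcal A_N$. Call $x^*$ *good* if $G_{x^*}$ holds, $|k_{x^*}|\le K^3$, and $x^*$ is at distance at least $\sqrt N$ from $\mathbb Z^2\setminus\mathcal A_N$. Then
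$$\lim_J\limsup_K\limsup_N\mathbb P(H(x^*)>b_n+z,\ x^*\text{ is not good})=0.$$

(d) For a fixed region, $Z_K^N(\mathcal A)-N^{-2}\sum_{x\in\mathcal A_N}\psi_x\to0$ in probability as $N\to\infty$ and then $K\to\infty$.

*Proof. The statements about $H$.* The maximiser $x^*$ over any fixed set is a function of the embedded walks. Given these walks, $X^i_{x^*}(0)-\sqrt{\pi L^i(x^*)}$ has bounded second moment, because $\Lambda^i_{x^*}(0)$ is a sum of exponentials of mean $\pi$. By the arithmetic–geometric mean inequality,
$$\mathbb P\big(H(x^*)>Y_{x^*}(0)+A\big)\le C/A^2 .$$

By (3) with $K=n$, $\mathbb P(U_x(0)\le A)\le C_An^Ce^{-2n}$. So (6) allows us to discard sites outside $\mathcal V$. The first part of (a) now follows from (12) at level $0$.

On $\Omega_A\cap\{U_x(0)\le A\}$, (11) forces $|X_x(0)-2n\mathbf e|\le C_A\sqrt{n\log n}$. So (G3) holds if $J\ge A$. Lemma 4 and (9) give
$$\mathbb P(\Omega_A,\ U_x(0)\le A)\le C_AK_x^Ce^{-2n}.\tag{15}$$
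With (6), this proves the first part of (b). It also disposes of the boundary layer in (c).

For the rest of (c), add one violation to the event in (15). Apply Lemma 4, the Markov property at the level of the violation, and (9) on each side of that level. In units of $C_{A,\mathcal A}\,e^{-2n}$, the resulting bounds are:

* $w(r)^{5\gamma-3/2}=w(r)^{-5/4}$ for a failure of (G2) at level $r$;
* $K^{2\gamma-3/4}$ for a failure of the second condition of (G1);
* $e^{-cK^{1/3}}$ for a failure of the first condition of (G1), where we use the Gaussian tail above level $n-K$ in place of (9).

The first bound sums to $O(J^{-1/4})$. Finally, (5), (7) and (14) give $\mathbb P(G_x,|k_x|>K^3)\le C_Je^{-2n+CK-cK^2}$. Summing over $x$, and letting $A\to\infty$ last, proves (c).

*The statements about $Z$.* By (3) and (6), sites with $K_x>K/2$ contribute a vanishing expectation as $K\to\infty$. The same is true of the event $|X_x(n-K)-2K\mathbf e|>K^{2/3}$.

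Off that event, and for $K_x\le K/2$, apply Lemma 4 from level $n-K_x$ to level $b=n-K$. It bounds $\mathbb E[\Psi_K;\Omega_A]$ by
$$C_AK_x^C\sup_{|\xi|\le C_AK_x}\mathsf Q_\xi\big[1+U(n-K)_+;\ (12)\text{ holds down to level }n-K\big].$$
By Lemma 3(a) this is at most $C_AK_x^C$. With (6), this proves the remaining parts of (a) and (b).

If we add the restriction $2K-Y_x(n-K)<K^{1/4}$, then (9) improves the bound to $C_{A,\mathcal A}K^{\gamma-3/4}$. The event $|k_x|>K^3$ contributes a vanishing expectation by (3), (7) and Cauchy–Schwarz. This proves (d). ∎

## 6. One-point asymptotics

For $\varrho\ge0$, let $I_x$ be the indicator of the following event:

* $G_x$ holds and $|k_x|\le K^3$;
* $H(x)>b_n+z$;
* $x$ is the lexicographically first maximiser of $H$ on the vertices of $D_x(\varrho)$.

**Proposition 7.** There are finite constants $c(J,\varrho)\ge0$, depending only on $m,J,\varrho$, that are nonincreasing in $\varrho$ and satisfy $c(J,0)>0$, such that for $x\in\mathcal A_N$ and large $N$,
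$$\Big|\,N^2\,\mathbb E[I_x\mid\mathcal F_x]-c(J,\varrho)e^{-2z}\,\mathbb E[\psi_x\mid\mathcal F_x]\Big|\le\epsilon_K\,\mathbb E[\psi_x\mid\mathcal F_x].$$
Here $\epsilon_K\to0$ as $K\to\infty$ for fixed $J,z$, and $\epsilon_K$ does not depend on $\varrho$.

*Proof.* Since $K^3e^{-(\log K)^2/3}\to0$, Lemma 1 reduces the claim to the laws $\mathbf P_k$ with $|k|\le K^3$. We may assume that all $k^i\ge1$, since otherwise both expectations vanish. There are finitely many such $k$, and $\mathbf E_k\psi_x$ is positive and independent of $n$. So errors $o(e^{-2n})$ are harmless.

By Lemma 2 we may pass to the hybrid model, restricted to $|X_x(r_0)-2n\mathbf e|\le2n^{3/4}$. This perturbs the conditions below level $r_0$ by $o(1)$, in one direction for the upper bound and in the other for the lower bound. The limit computed below is the same for both perturbations.

Let $\tilde I$ be the perturbed event, $\xi=X_x(n-K)$ and $u=U_x(n-K)$. The product in (10) is $(1+o_K(1))(K/n)^{m/2}$. So (8) and (10) give
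$$\mathbf P_k(\tilde I)=(1+o_K(1))\,e^{-2n-2z}\,\mathbf E_k\Big[\psi_x\,\frac{n^{3/2}}u\,\mathsf Q_\xi\big[\mathcal De^{vU(0)};\tilde I\big]\Big].\tag{16}$$
We evaluate the inner expectation for $\xi$ satisfying (G1). Its integrand is at most $e^{2J+1}$, so events of $\mathsf Q_\xi$-probability $O(n^{-2})$ can be ignored. This removes the restriction at level $r_0$ and the second condition of (G3).

*Step 1: removing $\mathcal D$.* If $X^i(n-s)\ge s/\sqrt m$ for all $i$ and $s\ge K$, then $\mathcal D\ge1-C/K$. A violation with $s-K\in[l-1,l]$ has probability at most $Ce^{-c(K+l)}$. For $l\le n/2$, apply the Markov property at level $n-K-l$ and then (9). Larger $l$ can be ignored. The total contribution of violations is at most $C_Je^{-cK}n^{-3/2}$. So we may replace $\mathcal D$ by $1$.

*Step 2: linearising $H$.* Let $V$ be the component of $\tilde X(\Lambda_x(0))$ orthogonal to $\mathbf e$. For vertices $y\in D_x(\varrho)$ put
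$$\chi_y=\langle\tilde X(\pi L(y))-\tilde X(\Lambda_x(0)),\mathbf e\rangle .$$
Under $\mathsf Q_\xi$, the vector $V$ is independent of $(U,\chi)$. Moreover $|V|^2/n$ converges in law to a chi-square variable with $m-1$ degrees of freedom.

We may assume $|V|,|U(0)|\le n^{0.6}$, and that the finitely many vectors $\tilde X(\pi L(y))-\tilde X(\Lambda_x(0))$ have norm at most $\log n$. Taylor expansion of the geometric mean then gives
$$H(y)=b_n+z-U(0)+\chi_y-\frac{|V|^2}{4n}+o(1).$$
Up to $o(1)$, the conditions on $H$ are therefore
$$\chi_x>U(0)+\frac{|V|^2}{4n},\qquad \chi_x>\chi_y\quad(y\in D_x(\varrho),\ y\ne x).\tag{17}$$

*Step 3: the middle levels.* Let $a_1=n-K-\lfloor\sqrt n\rfloor$, and choose $a_2\in\mathcal R$ within $1$ of $\sqrt n$. Put $\hat U(r)=U(r)-U(0)$ for $r\le a_2$. By (Z1), the following are independent: the path of $U$ above $a_1$, its increments on $[a_2,a_1]$, and $(\hat U,\chi,V)$.

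Let $E_1$ be the event that (G2) holds at levels $\ge a_1$. Let $E_2(u_0)$ be the event that (17) holds and (G2) holds at levels $\le a_2$, with $U$ replaced by $u_0+\hat U$. Put $u_1=U(a_1)$ and $u_2=u_0+\hat U(a_2)$. Integrating out the middle increments, our expectation becomes
$$\int_{-\infty}^Je^{vu_0}\,\mathsf Q_\xi\big[p_n(u_1,u_2);E_1\cap E_2(u_0)\big]\,du_0,$$
where $p_n$ is the Brownian transition density over $[a_2,a_1]$, killed on violating (G2).

We may assume $0\le u_1,u_2\le n^{1/3}$. A Brownian bridge of length $t$ between positive points $\alpha,\alpha'$ stays positive with probability $1-e^{-2\alpha\alpha'/t}$. Staying above $n^\gamma$ implies (G2). Conversely, (G2) implies staying above $-n^\gamma$, except with superpolynomially small probability. Hence, uniformly,
$$n^{3/2}p_n(u_1,u_2)=\big(\sqrt{2/\pi}+o(1)\big)u_1u_2+O\big(n^\gamma(u_1+u_2+n^\gamma)\big).$$

By Lemma 3(a), $E_1$ and $E_2(u_0)$ have probabilities $O(n^{-1/4})$, while $\mathsf Q_\xi[u_1;E_1]$ and $\mathsf Q_\xi[u_2;E_2(u_0)]$ are $O(1)$. Here the constants may depend on $J,K$ and grow at most linearly in $|u_0|$. Since $\gamma<1/4$, the error term vanishes in the limit, and the main term factorises.

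*Step 4: the two ends.* Lemma 3(b) and $u\ge K^{1/4}-o(1)$ give
$$\mathsf Q_\xi[u_1;E_1]=u+O(K^\gamma+u^{2\gamma})=u(1+o_K(1)).$$

For the other end, fix an integer $j_1\ge J$ such that $D_x(j_1)$ contains the supports of the observables in (17). By (Z1) and (Z4), the Gaussian vector $\big((\hat U(j))_{j=1}^{j_1},\chi\big)$ converges in law and is independent of the increments of $\hat U$ beyond $j_1$. The law of $\hat U$ does not depend on $n$. By Gaussian regression, we can therefore realise this convergence, and that of $|V|^2/n$, almost surely with $\hat U$ fixed.

For almost every $u_0$, equality in any of the limiting conditions has probability zero. For $\chi_x=\chi_y$ this uses the positive variance in (Z4).

Condition on $u_0+\hat U(j_1)=u'\ge j_1^\gamma$. By Lemma 3(b), the expectation of $u_2$ on survival from $j_1$ to $a_2$ converges to
$$R(u')=u'-\mathbb E[u'+\beta(\sigma)],\qquad\sigma=\min\{s\in\mathbb N:u'+\beta(s)<(j_1+s)^\gamma\}.$$
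Indeed, since $r_0\to\infty$ and the perturbation tends to $0$, the actual killing time almost surely equals $\sigma$ for large $n$. The $L^2$ bound in Lemma 3(b) gives uniform integrability. It also gives $R(u')=u'+O(j_1^\gamma+u'^{2\gamma})$.

By dominated convergence, the limit
$$c(J,\varrho)=e^{-2\kappa}\sqrt{2/\pi}\,\lim_{n\to\infty}\int_{-\infty}^Je^{vu_0}\,\mathsf Q_\xi[u_2;E_2(u_0)]\,du_0$$
exists and is finite. It is nonincreasing in $\varrho$, and it does not depend on $K,\xi,z$, the stopping rule or the perturbation. Substituting into (16), with $e^{-2n}=e^{-2\kappa}N^{-2}$, proves the estimate.

Finally let $\varrho=0$ and $j_1=J\ge4$. For sufficiently negative $u_0$, (17) has positive limiting probability. The increment $\hat U(J)-\hat U(3)$ is independent of $(\chi_x,\hat U(3),V)$, and it can make $u'$ so large that $R(u')>0$. Thus $c(J,0)>0$. ∎

## 7. The two-point bound

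**Lemma 8.** For $x\in\mathcal A_N$ we have $\mathbb P(G_x)\le C_JK^Ce^{-2n}$. If also $y\in\mathcal A_N$, $j=\rho(y-x)\ge J+3$ and $j'=\min(j,n-K)$, then
$$\mathbb P(G_x\cap G_y)\le C_JK^Ce^{-2n}\,e^{-2j'-w(j')^\gamma}.$$

*Proof.* Let $G'_x$ consist of (G3) and of (G2) at the levels $r$ with $|r-j|\ge1$. These levels around $x$ miss $D_y(j-2)$. At least one of the levels $n-K$ and $n-K-3$ is retained. Lemma 4, started from that level, and (9) give
$$\mathbb P(G'_x)\le C_JK^Ce^{-2n}.\tag{18}$$
The same argument bounds $\mathbb P(G_x)$ and the hybrid version of $\mathbb P(G'_x)$.

*Case $j\ge r_0/2$.* Put $s=n-j'$ and $\Delta=\log^2s$. Let $a$ be the largest point of $\mathcal R$ not exceeding $j'-2-\Delta$. Then $j'-a\le C\log^2s$, and $G'_x\in\mathcal F_y(a,\Delta)$. On $G_y$ we have $|X_y(a)|\le Cs$, and $s^2e^{-\Delta/3}\le C$. By (5) and (14),
$$\mathbb P(G_y\mid\mathcal F_y(a,\Delta))\le C_Jw(a)^Ce^{-2a-\frac32w(a)^\gamma}\le C_Je^{-2j'-w(j')^\gamma}.$$
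The last step uses $\log^2s=o(w(j')^\gamma)$, which holds because $r_0^\gamma\ge(\log n)^{5/2}$. Combine this with (18).

*Case $j<r_0/2$.* Put $a=\lfloor j\rfloor-2\ge J$. The event $G_y$ implies
$$Y_y(0)-Y_y(a)\ge va+a^\gamma-J.$$
Apply Lemma 2 at $x$ to the intersection of this event with $G'_x$. By (Z2), in the hybrid model this increment is a centred Gaussian of variance $a$, independent of $G'_x$. Its tail probability is at most
$$C_Je^{-v^2a/2-va^\gamma}\le C_Je^{-2j-j^\gamma}.$$
Combine this with the hybrid version of (18). The negligible errors are smaller than the claimed bound. ∎

## 8. Proof of the Theorem

Let $Z_K(\mathcal A)$ be the integral defining $Z_K$, restricted to $\mathcal A$.

### Step 1. Convergence at the coarse scale

For fixed $K$, we claim that $Z_K^N(\mathcal A)$ converges in law to $Z_K(\mathcal A)$, where $\mathcal A$ is a region, its complement in $\square$, or $\square$ itself.

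By Donsker's theorem, couple the stopped rescaled walks so that they converge almost surely to the stopped $W^i$. Fix $h>0$. For almost every $x$, the number of upcrossings from level $n-K$ to level $n-K+h$ around $\lfloor Nx\rfloor$ converges to the number of Brownian crossings from radius $e^{-K}$ to radius $e^{-K+h}$.

In both models, the local times accumulated between successive upcrossings are independent exponentials of mean $2h$. By (2) and the law of large numbers, $2h$ times the crossing number approximates the local time in probability as $h\to0$, uniformly in $N$. Hence
$$\Lambda^i_{\lfloor Nx\rfloor}(n-K)\to\lambda^i_x(e^{-K})\quad\text{in probability, for almost every }x.\tag{19}$$
The bounds (3) give uniform integrability, and the claim follows. In particular, $(Z_K)$ is tight by Lemma 6(a).

### Step 2. Poisson approximation

Fix a region $\mathcal A$ and take $\varrho=K$. Define
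$$p_x=\psi_x\,\frac{\mathbb E[I_x\mid\mathcal F_x]}{\mathbb E[\psi_x\mid\mathcal F_x]},\qquad\eta=\sum_{x\in\mathcal A_N}I_x,\qquad\Sigma=\sum_{x\in\mathcal A_N}p_x,$$
with $0/0=0$. Then $\mathbb E[I_x-p_x\mid\mathcal F_x]=0$.

Write $x\sim y$ if $D_x(n-K+\log^2K)$ and $D_y(n-K+\log^2K)$ intersect. If $y\not\sim x$, then $I_y$ and $p_y$ are functions of the pieces around $y$, so they are $\mathcal F_x$-measurable.

Let $\Phi(t)=\mathbb E[t^\eta e^{-t\Sigma}]$ for $t\in[0,1]$. Then $\Phi(0)=\mathbb P(\eta=0)$, $\Phi(1)=\mathbb Ee^{-\Sigma}$, and
$$\Phi'(t)=\sum_x\mathbb E\big[(I_xt^{\eta-I_x}-p_xt^\eta)e^{-t\Sigma}\big].$$
In the $x$-th term, replace $\eta-I_x$, $\eta$ and $\Sigma$ by the corresponding sums over $y\not\sim x$. The term then has mean zero. Bounding the replacement error gives
$$|\mathbb P(\eta=0)-\mathbb Ee^{-\Sigma}|\le\sum_{x\sim y,\,x\ne y}\mathbb E[I_xI_y]+\sum_{x\sim y}\mathbb E[2I_xp_y+p_xp_y].\tag{20}$$

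For $x\ne y$, we have $I_xI_y=0$ when $\rho(x-y)\le K$. By Lemma 8, the first sum in (20) is at most
$$C_JK^C\Big(\sum_{l\ge K-1}e^{-l^\gamma}+e^{2\log^2K-K^\gamma}\Big).$$

By (G1), $\psi_y\le K^Ce^{2K-2K^{1/4}}$. So Proposition 7 gives the deterministic bound
$$\sum_{y\sim x}p_y\le C_JK^Ce^{2\log^2K-2K^{1/4}}.$$
Also $\mathbb E\Sigma=\mathbb E\eta\le C_JK^C$ by Lemma 8. Thus (20) tends to $0$ as $N\to\infty$ and then $K\to\infty$.

Let $c(J)=\lim_{\varrho\to\infty}c(J,\varrho)$. By Proposition 7 and Lemma 6(a),(d), $\Sigma-c(J)e^{-2z}Z_K^N(\mathcal A)\to0$ in probability, in the same order of limits.

If $\eta\ge1$, then $H^*(\mathcal A)>b_n+z$. Conversely, a good maximiser above $b_n+z$ has $I_{x^*}=1$. So Lemma 6(c) and Step 1 give
$$\lim_J\limsup_K\limsup_N\Big|\mathbb P(H^*(\mathcal A)\le b_n+z)-\mathbb E\exp\big(-c(J)e^{-2z}Z_K(\mathcal A)\big)\Big|=0.\tag{21}$$
The second term does not depend on $N$. So the first term converges as $N\to\infty$.

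### Step 3. The constant

Take the exit rule $(\mathsf a,\mathsf h,\mathsf q)=(1,1,\infty)$ and the region $\mathcal A_0=[0.6,0.8]^2$. We claim that
$$\liminf_N\mathbb P(H^*(\mathcal A_0)>b_n)>0.\tag{22}$$

Take $z=0$ and $\varrho=0$. Fix $J$, and then $K$ large with $\epsilon_K<c(J,0)/2$. With probability at least $(c/K)^m-Ce^{-cK^2}>0$, all $k^i_x\ge1$ and $|k_x|\le K^3$. By Lemma 1, $\mathbb E\psi_x$ is then bounded below uniformly in $N$ and $x$. Proposition 7 bounds $\mathbb E\eta$ from below, and Lemma 8 bounds $\mathbb E\eta^2$ from above. The second moment inequality gives (22).

Let $F(z)=\lim_N\mathbb P(H^*(\mathcal A_0)\le b_n+z)$. Then $F(0)<1$, and $F(z)\to1$ as $z\to\infty$ by Lemma 6(a). Let $\hat Z$ be a subsequential limit in law of $Z_K(\mathcal A_0)$. By (21),
$$\mathbb E\exp(-c(J)e^{-2z}\hat Z)\to F(z)\qquad(J\to\infty).$$

Since $F(0)<1$, we have $\mathbb P(\hat Z>0)>0$. So the Laplace transform of $\hat Z$ is strictly decreasing, and $c(J)$ converges to some $c_*\in(0,\infty]$. If $c_*=\infty$, then $F\equiv\mathbb P(\hat Z=0)<1$, which is false. Thus $c_*\in(0,\infty)$, and it depends only on $m$.

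Return to a general rule. Replace $c(J)$ by $c_*$ in (21), and let the regions exhaust $\square\setminus\Gamma$, using Lemma 6(b). We obtain
$$\limsup_K\limsup_N\Big|\mathbb P(H^*(\square)\le b_n+z)-\mathbb E\exp(-c_*e^{-2z}Z_K)\Big|=0.\tag{23}$$
Hence both terms converge, to the same limit. Since $z$ is arbitrary and $(Z_K)$ is tight, $Z_K$ converges in law to a finite variable. For the exit rule this is the convergence in (b), with the constant $2\kappa$ absorbed into $c'_m$.

### Step 4. Deterministic time

Put $t=2N^2$ and fix $\epsilon>0$. For an integer $p$, let $\tau^\pm$ be the rules with parameters $(e^{\pm\epsilon}p,\ e^{\pm\epsilon}/p,\ p^2)$.

A passage between lines takes $2\lceil\mathsf hN\rceil^2$ steps on average, with variance $O(\mathsf h^4N^4)$. So for large $p$ and then large $N$, all walks satisfy $\tau^-\le t\le\tau^+$ with probability at least $1-\epsilon$. Likewise all Brownian motions satisfy $\tau^-\le1\le\tau^+$ with probability at least $1-\epsilon$.

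The rule $\tau^\pm$ at scale $N$ is the rule $(p,1/p,p^2)$ at scale $e^{\pm\epsilon}N$. If $F_p$ is the limit in (23) for the latter rule, the limits for $\tau^\pm$ are therefore $F_p(z\mp2\epsilon)$. Since $F_p$ has the form $\mathbb E\exp(-\hat Ze^{-2z})$, it is $1$-Lipschitz.

Both the maximum of $H$ and $Z_K$ increase with the stopping times. Hence all limit points of
$$\mathbb P\big(\sqrt{m\pi}\,T_t^{1/(2m)}\le b_n+z\big)\qquad\text{and of}\qquad\mathbb E\exp(-c_*e^{-2z}Z_K)\ \text{ with }\tau^i=1$$
lie in $[F_p(z-2\epsilon)-\epsilon,\ F_p(z+2\epsilon)+\epsilon]$. This interval has length at most $6\epsilon$. So both quantities converge to the same limit.

Comparison with $\tau^+$ shows that $(Z_K)$ is tight, so it converges in law to a finite $Z$. Finally,
$$b_n=\log t-\tfrac{m+3}4\log\log t+\text{const}+o(1),$$
which gives the convergence in (a).

### Step 5. Positivity of $Z$ and $Z'$

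The event in (22) depends only on the paths after they leave $[-N/2,N/2]^2$. Its probability is therefore harmonic in each starting point inside that square. By Harnack's inequality, (22) holds uniformly over starting points in $[-N/3,N/3]^2$.

Consider the segments of the walks between their exits from the squares of half-side $4^{-l-1}N$ and $4^{-l}N$. Given the past, with probability at least $c$ these segments alone produce a site with $H>b_{n-l\log4}\ge b_n-3l$.

Use the values $l_0<l\le2l_0$. All these segments end before step $2N^2$, with probability tending to $1$ as $l_0\to\infty$. So in both (a) and (b),
$$\lim_{l_0\to\infty}\limsup_N\mathbb P(\max H\le b_n-6l_0)=0.$$
Letting $z\to-\infty$ in the limit laws gives $\mathbb P(Z=0)=\mathbb P(Z'=0)=0$.

### Step 6. Identification for one walk

Let $m=1$, use the exit rule, and put $Y=\lambda_x(e^{-K})^{1/2}$. Jego [9, Theorem 1.1] proved that
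$$\sqrt K\,e^{-2K}\int_{[-1,1]^2}(2K-Y)e^{2Y}dx\qquad\text{and}\qquad M_K=Ke^{-2K}\int_{[-1,1]^2}e^{2Y}dx$$
converge in probability to finite limits. The first limit is the total mass of the critical chaos.

His convention sets $Y=0$ when the circle is not contained in the square. This does not matter here, because by (3) and (19) the points within $e^{-K}$ of the boundary contribute $O(K^Ce^{-K})$ to $\mathbb EZ_K$.

By Step 1 of Lemma 5 and (19), with probability tending to $1$ we have $Y\le2K+K^{1/4}-1$ for almost every $x$. On that event, $Z_K$ differs from the first expression by at most $K^{-1/4}M_K+o_{\mathbb P}(1)$. Thus $Z_K$ converges in probability to the total mass of the critical chaos. This completes the proof. ∎
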